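\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcG{\mathcal{G}}
\def\mcQ{\mathcal{Q}}
\def\mcK{\mathcal{K}}
\def\mcJ{\mathcal{J}}
\def\mcC{\mathcal{C}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\dist{\operatorname{dist}}

\begin{document}
\title[Restoration of isotropy at the percolation threshold]{Restoration of isotropy at the percolation threshold in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give the open edges of bond percolation on $\Z^2$ independent conductances, whose law may depend on the direction of the edge. We prove that the effective conductivity becomes isotropic as $p\downarrow 1/2$. In every direction it equals $\kappa\,(1+O((p-1/2)^\alpha))$ times the conductivity of the network with unit conductances, where $\kappa$ is a scalar and $\alpha>0$ is an absolute constant. The same $\kappa$ relates the two-point resistances of the two networks at $p=1/2$. This confirms a prediction from the late 1970s, of which strong homogenization on the Sierpi\'nski carpet is the deterministic analogue. The proof does not use conformal invariance.
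\end{abstract}

\maketitle

\section{Introduction}

Diffusions on fractals were first studied in order to understand conduction in disordered media near the percolation threshold. Self-similar sets such as the Sierpi\'nski carpet served as tractable substitutes for the critical cluster, and several predictions about percolation have since been verified for these substitutes. This paper concerns one such prediction, the restoration of isotropy, and proves it for percolation itself.

Brownian motion on the carpet was constructed by Barlow and Bass \cite{BB}, and its uniqueness was proved in \cite{BBKT}. Barlow, Hattori, Hattori and Watanabe \cite{BHHW} gave the level-$n$ pre-carpet conductivity $1$ horizontally and $1/r$ vertically. They showed that the ratio $H_n(r)$ of the two directional resistances is eventually bounded above and below by constants independent of $r$, and they conjectured that $H_n(r)\to1$. This \emph{strong homogenization} conjecture was recently proved by Cao, Chen and Qiu \cite{CCQ}.

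The corresponding question for percolation is older. Keep each edge of $\Z^2$ with probability $p>1/2$, and give it conductance $1$ if it is horizontal and $1/r$ if it is vertical. Let $H(p,r)$ be the ratio of the horizontal and vertical effective conductivities, so that $H(1,r)=r$. Shklovskii \cite{Sh} predicted that the anisotropy of a conducting network disappears at the threshold, as a power of $p-p_c$. In this model the prediction includes the statement
\begin{equation}\label{e:conj}
\lim_{p\downarrow1/2}H(p,r)=1\quad\hbox{ for every }r\in(0,\infty).
\end{equation}
Smith and Lobb \cite{SL} observed the effect in two-dimensional samples. It was then studied by approximate renormalization \cite{LFT} and on exactly solvable fractals \cite{VK}. To our knowledge \eqref{e:conj} has remained unproved.

The closest rigorous work concerns the critical point. \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} obtained the scaling limit of the resistance metric, with unit conductances, for critical site percolation on the triangular lattice. They build on the tightness and uniqueness theorems of \cite{AMY,MY} for conformal loop ensembles. Their tightness argument also applies to $\Z^2$, and convergence of the square-lattice interfaces to the loop ensemble has recently been announced \cite{OA}. That route may well give a qualitative comparison of different conductances at $p=1/2$. It identifies limits by compactness, however, so it gives no rate, and the results of \cite{DMMY} do not concern $p>1/2$. For the near-critical conductivity in high dimensions, see \cite{GHL}.

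Our main result, Theorem \ref{thm1}, proves \eqref{e:conj} with a polynomial rate. It allows arbitrary independent conductances which, together with their inverses, have finite second moments. It also shows that near the threshold the conductances affect the conductivity only through one scalar $\kappa$. Theorem \ref{thm2} shows that the same scalar governs resistances on critical clusters.

\smallskip

The proof rests on the following observation. Call a piece of a cluster a \emph{lens} if it is attached to the rest by exactly two edges (a further condition is added in Section \ref{sec5}). Seen from outside, a lens is a single resistor. Changing the conductances multiplies its effective conductance by a number $\rho$, whatever the direction of the macroscopic current. We show that any family of lenses which occurs with positive probability, at a positive proportion of scales, carries all but a polynomially small part of the energy of every harmonic function. Now let $\kappa$ be a median of $\rho$. The lenses with $\rho\le\kappa$ form such a family, and the Dirichlet principle bounds the conductivity from above. The lenses with $\rho\ge\kappa$ form another, and Thomson's principle gives the matching lower bound. Neither a scaling limit nor an ergodic theorem for the law of $\rho$ is needed.

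Several ingredients have precedents. Comparing two energies through their extreme ratios is the method of \cite{BBKT,CCQ}, and of \cite{GM,MY} in random geometry. The local surgery in Section \ref{sec3} is in the spirit of Aizenman and Grimmett \cite{AG}, and uses the faces of \cite{GPS} in the form given in \cite{DM}. Section \ref{sec4} plays the role of the a priori estimates of \cite{AMY,DMMY}; we prove from scratch the version we need. Section \ref{sec5} uses Widman's hole-filling argument \cite{Wi}.

We prove an upper bound on the anisotropy, and do not show that it follows an exact power law. The anisotropy is in the conductances only: all edges are open with the same probability. The argument is planar.

\medskip

Distances and diameters are taken in the $\ell^\infty$ norm. We write $\La(x,r):=x+[-r,r]^2$ and $\La_r:=\La(0,r)$. We omit integer parts, and shifts by half a lattice spacing for dual paths. The positive constants $c,C$ may change from line to line and never depend on the scale or on the law of the conductances.

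Section \ref{sec2} states the results. Section \ref{sec3} shows that an annulus can be cut using only edges of a prescribed local type. Section \ref{sec4} deduces resistance estimates, and Section \ref{sec5} shows that lenses exhaust the energy. The main theorems are proved in Section \ref{sec6}.

\section{Main theorems}\label{sec2}

Under $\bP_p$, let $\omega$ be Bernoulli bond percolation on $\Z^2$ with parameter $p$. Let $w=(w_e)$ be positive random variables, independent of each other and of $\omega$. We assume that the law of $w_e$ depends only on whether $e$ is horizontal or vertical, and that for some $\Theta\ge1$,
\begin{equation}\label{e:mom}
\bE[w_e^2]\le\Theta^2\quad\hbox{and}\quad\bE[w_e^{-2}]\le\Theta^2\quad\hbox{ for all }e.
\end{equation}
Fix an orientation of the edges, and let $\nabla f(e)$ be the increment of $f$ along $e$. For a set $A$ of edges, put
\[
\mcE^w_A(f):=\sum_{e\in A,\ e\text{ open}}w_e\,(\nabla f(e))^2 .
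\]
We drop the superscript when $w\equiv1$, and the subscript when the sum is over the whole network under consideration. The word \emph{harmonic} always refers to the open edges with unit conductances.

\subsection{Strong homogenization at the threshold}
For a Euclidean unit vector $\xi$, the \emph{effective conductivity} in direction $\xi$ is
\[
\sigma^w(p,\xi):=\lim_{L\to\infty}\frac1{(2L)^2}\,\bE_p\Big[\min\big\{\mcE^w_{\La_L}(f):\ f(x)=\xi\cdot x\hbox{ on }\partial\La_L\big\}\Big].
\]
The limit exists by subadditivity and is a quadratic form in $\xi$; see \cite{JKO} for background. For $w\equiv1$ it does not depend on $\xi$, by symmetry, and we denote it by $\sigma(p)$. It is positive for $p>1/2$ \cite{GK}.

\begin{theorem}\label{thm1}
There are absolute constants $\alpha,C>0$ with the following property. For every $w$ as above there is $\kappa\in[\Theta^{-1},\Theta]$ such that
\[
\left|\log\frac{\sigma^w(p,\xi)}{\kappa\,\sigma(p)}\right|\le C\Theta^2\,(p-1/2)^\alpha
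\]
for all $p\in(1/2,1]$ and all unit vectors $\xi$.
\end{theorem}

Taking deterministic conductances $1$ and $1/r$ gives \eqref{e:conj}.

\begin{corollary}[Restoration of isotropy]
For all $r>0$ and $p\in(1/2,1]$,
\[
|\log H(p,r)|\le C\,(r\vee r^{-1})^2\,(p-1/2)^\alpha .
\]
\end{corollary}

\subsection{Universality of resistances on critical clusters}
If $x\ne y$ lie in the same open cluster, let $R^w(x,y)$ and $R(x,y)$ be the effective resistances between them for the conductances $w$ and $1$.

\begin{theorem}\label{thm2}
With $\kappa$ as in Theorem \ref{thm1}, and with absolute constants $\alpha,C>0$,
\[
\bE_{1/2}\left[\,\Big|\log\frac{\kappa\,R^w(x,y)}{R(x,y)}\Big|\ \middle|\ x\leftrightarrow y\right]\le C\Theta^2\,|x-y|^{-\alpha}\quad\hbox{ for all }x\ne y.
\]
\end{theorem}

Both resistances in Theorem \ref{thm2} are computed in the same configuration. Thus the comparison holds sample by sample, and not only in distribution.

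\section{Cutting along marked edges}\label{sec3}

In Sections \ref{sec3}--\ref{sec5} we take $p=1/2$ and write $\bP=\bP_{1/2}$. A dual path is \emph{blocking} if every edge that it crosses is closed. Blocking clusters are the components formed by such paths. The open edges crossed by a dual circuit are its \emph{gates}.

The \emph{cross} $(x,m)$ is the union of the rectangles
\[
H(x,m):=x+[-2m,2m]\times[-m,m],\qquad V(x,m):=x+[-m,m]\times[-2m,2m].
\]
It consists of its \emph{centre} $\La(x,m)$, two horizontal \emph{ends} and two vertical ends.

\subsection{Standard estimates}
We use the following known facts. For (P1) see \cite{Gr}. For (P3) and (P4) see \cite{Ke,KSZ,No}, and for the square lattice also \cite[Appendix]{SS} and \cite{DMT}. For (P5) see \cite{GPS} and \cite[Section 3]{DM}.

\smallskip

\noindent\textbf{(P1) Crossings.} An open or blocking crossing of a fixed polygonal corridor, or circuit in a fixed annulus, has probability bounded below uniformly under dilations. The probability that $\La_r$ is connected to $\partial\La_R$ is at most $C(r/R)^c$. In an annulus of fixed aspect ratio, the maximal number of edge-disjoint open crossings has an exponential tail, uniformly in the scale. The same holds for blocking crossings.

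\smallskip

\noindent\textbf{(P2) Gluing.} Let $I^+,I^-$ be disjoint sets of edges. Let $E,E'$ be events that are increasing in $\omega|_{I^+}$ and decreasing in $\omega|_{I^-}$, and suppose that $E'$ depends on these edges only. Then $\bP(E\cap E')\ge\bP(E)\bP(E')$. This is the Harris inequality, applied after conditioning on all other variables.

\smallskip

\noindent\textbf{(P3) Six arms.} The probability that $\La_R\setminus\La_r$ is crossed by six disjoint arms, five of which are in cyclic order open, open, blocking, open, blocking, is at most $C(r/R)^{2+c}$.

\smallskip

\noindent\textbf{(P4) Four arms.} Let $\pi(r,R)$ be the probability of four alternating arms in $\La_R\setminus\La_r$. For $r\le s\le R$,
\[
\pi(r,R)\asymp\pi(r,s)\pi(s,R)\quad\hbox{and}\quad \pi(r,R)\ge c(r/R)^{2-c}.
\]
Prescribing where the arms land costs only a constant factor. We use this in the following form. For $\ell\ge100m$ and $y\in\La(x,\ell/2)$, let $\mathsf A(y)$ be the event that
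\begin{itemize}
\item open paths in $H(x,\ell)$ join its left and right sides to the left and right sides of $\La(y,m)$;
\item blocking paths in $V(x,\ell)$ join its top and bottom to the top and bottom of $\La(y,m)$;
\item within $\La(y,2m)$, each of these four paths stays in the corresponding end of the cross $(y,m)$.
\end{itemize}
Then $\bP(\mathsf A(y))\asymp\pi(m,\ell)$.

\smallskip

\noindent\textbf{(P5) Flower domains.} Let $K\ge2$. In $\La(x,Kr)\setminus\La(x,r)$, explore every interface that starts on the outer boundary, until it leaves the annulus. For each $\eps>0$ there is $\eta>0$ such that, with probability at least $1-\eps$, the interfaces that reach the inner boundary do so at points at least $\eta r$ apart. If there are exactly four such interfaces, the unexplored component $\mcF$ containing $\La(x,r)$ is simply connected. Its boundary consists of four \emph{petals}, which are alternately open and blocking paths and which join consecutive endpoints outside $\La(x,r)$. Given $\mcF$ and all variables outside it, the variables inside have their original product law.

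\subsection{Necks and rules}
An edge $e$ is a \emph{neck} of the cross $(x,m)$ if $H(x,m)$ has an open left-right crossing and every open left-right crossing of $V(x,m)$ uses $e$. A neck lies in the centre. By duality, blocking paths in $V(x,m)$ join its two dual endpoints to the top and the bottom. Being a neck is increasing in the horizontal ends and decreasing in the vertical ends.

We will often \emph{attach} an open path to a horizontal end. This means that the path traverses the end from its outer side to the centre, and that the end has an open vertical crossing. The path is then connected to every open left-right crossing of $H(x,m)$. Blocking paths are attached to vertical ends in the same way.

A \emph{rule of scale $m$} assigns a set of \emph{admissible} edges to each realization of $(\omega,w)$ in $\La_m$. Its \emph{density} is the probability that the cross $(0,m)$ has an admissible neck. We translate the rule to each $y\in10m\Z^2$, and \emph{mark} the first admissible neck of $(y,m)$, in a fixed order, if there is one. Marked edges are thus at least $8m$ apart, and the mark of $y$ is determined by the variables in $\La(y,2m)$. In the \emph{trivial rule} every edge is admissible.

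\begin{lemma}\label{lem:amp}
Consider a rule of scale $m$ and density at least $q$. Let $\ell\ge100m$ and $x\in\Z^2$.
\begin{enumerate}
\item[(a)] For $y\in\La(x,\ell/2)$, with probability at least $cq\,\pi(m,\ell)$ the cross $(y,m)$ has an admissible neck, and all its necks are necks of $(x,\ell)$.
\item[(b)] With probability at least $cq^2$, the mark of some $y\in10m\Z^2\cap\La(x,\ell/2)$ is a neck of $(x,\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathsf G(y)$ be the event that $(y,m)$ has an admissible neck. Let $\mathsf T(y)$ be the event that its ends have the transversal crossings needed for attaching. The events $\mathsf A(y),\mathsf G(y),\mathsf T(y)$ are increasing in the horizontal ends and decreasing in the vertical ones. Apart from the ends, they depend on disjoint sets of variables. Conditioning outside the ends and using the Harris inequality, we see that their intersection has probability at least $cq\,\pi(m,\ell)$. The conclusion holds on this intersection.

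(b) Let $Y$ count the points $y$ of the grid for which the intersection occurs. Then $\bE Y\ge cq(\ell/m)^2\pi(m,\ell)$. With $d=|y-y'|\vee m$, independence and (P4) give
\[
\bP(\mathsf A(y)\cap\mathsf A(y'))\le C\pi(m,d)^2\pi(d,\ell)\le C\pi(m,\ell)^2(\ell/d)^{2-c}.
\]
Hence $\bE Y^2\le C(\ell/m)^4\pi(m,\ell)^2$, and $\bP(Y>0)\ge cq^2$.
\end{proof}

Applying (b) with $m=1$ shows that the trivial rule has density bounded below at all scales.

\subsection{The cutting lemma}
Two distinct blocking clusters of a box $W$ are \emph{linked} if some marked edge of $W$ has one dual endpoint in each. Such an edge is a \emph{link}.

\begin{lemma}\label{lem:link}
For all $q,\eps>0$ there is $\delta>0$ such that the following holds for every box $W=\La(x_*,\ell)$ and every rule of scale $m\le\delta\ell$ and density at least $q$. With probability at least $1-\eps$, any two distinct blocking clusters of $W$ that reach $\partial W$, and that both meet $\La(z,\delta\ell)$ for some $z\in\La(x_*,\ell/2)$, are linked.
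\end{lemma}

\begin{proof}
Call $(x,r)$ \emph{regular} if at most four interfaces cross $\La(x,Kr)\setminus\La(x,r)$ and their inner endpoints are $\eta r$ apart. By (P3) and (P5), we can fix $K$ and then $\eta$ so that, for large $r$, regularity fails with probability at most $\frac14(4K)^{-2}$.

Let $J$ be large, and put $r_j:=(4K)^{j-J-2}\ell$ for $0\le j\le J$. We will take $\delta$ so small that $r_0$ is a large multiple of $\delta\ell$, and hence of $m$. We consider the pairs $(x,r_j)$ with $x\in r_j\Z^2\cap\La(x_*,2\ell/3)$. Let $F(x,r)$ be the event that $(x,r)$ is regular and that two distinct unlinked blocking clusters of $W$ join $\La(x,r)$ to $\partial W$. We claim that
\begin{equation}\label{e:sum}
\sum_{(x,r)}\bP(F(x,r))\le Cq^{-4},
\end{equation}
with $C$ independent of $J$.

On $F(x,r)$ exactly four interfaces cross the annulus. A blocking path can enter the flower domain $\mcF$ only through a blocking petal, so each of the two clusters contains one of the two blocking petals. Therefore $F(x,r)$ is contained in the event $F'(x,r)$ that $(x,r)$ is regular with four petals and that, using only blocking paths in $W\setminus\mcF$:
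\begin{itemize}
\item each blocking petal is joined to $\partial W$, but they are not joined to each other;
\item no edge marked by a point $y$ with $\La(y,2m)\cap\La(x,Kr)=\emptyset$ has one dual endpoint joined to each of them.
\end{itemize}
This event is determined by $\mcF$ and the variables outside $\mcF$.

Condition on these variables, and suppose that $F'(x,r)$ occurs. Place two crosses of size $r/10$ at $x\pm(r/2,0)$. By Lemma \ref{lem:amp}(b), both have marked necks with probability at least $cq^4$. We also require open paths, attached to the horizontal ends, that join one open petal, the two crosses and the other open petal in series. Finally we require blocking paths that attach both top ends to one blocking petal and both bottom ends to the other.

These paths can be placed in corridors of width $c\eta r$, with those of opposite type disjoint. To reach a petal, a corridor leaves $\La(x,r)$ through the boundary arc spanned by that petal, and turns around one endpoint of the arc at a distance of order $\eta r$. A path along it meets that petal before any other part of $\partial\mcF$. By (P1) and (P2), all our requirements hold with conditional probability at least $cq^4$.

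When they hold, the open petals are joined inside $\mcF$, so the two blocking petals belong to distinct clusters of $W$. Both necks are links between these clusters. By the definition of $F'(x,r)$, every link between them lies in $\La(x,2Kr)$. Thus, with probability at least $cq^4\,\bP(F(x,r))$, there are two blocking clusters joining $\La(x_*,3\ell/4)$ to $\partial W$ whose set of links lies in $\La(x,2Kr)$ and has diameter at least $r/2$. A given pair of clusters has this property for only boundedly many $(x,r)$. The expected number of pairs is bounded, by (P1). Summing over $(x,r)$ proves \eqref{e:sum}.

Given $z$, let $x_0$ be the nearest point of $r_0\Z^2$, and let $x_j$ be the point of $r_j\Z^2$ nearest to $x_0$. Then $\La(z,\delta\ell)\subset\La(x_j,r_j)$ for all $j$, and the annuli $\La(x_j,Kr_j)\setminus\La(x_j,r_j)$ are disjoint. There are at most $C(4K)^{2J}$ such chains. For fixed $j_0$, the probability that some chain has fewer than $j_0$ regular members is at most
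\[
C(4K)^{2J}(J+1)^{j_0}\big(\tfrac14(4K)^{-2}\big)^{J-j_0},
\]
which tends to $0$ as $J\to\infty$. If every chain has $j_0$ regular members and the conclusion of the lemma fails, then at least $j_0$ of the events $F(x,r)$ occur. By \eqref{e:sum} this has probability at most $Cq^{-4}/j_0$. Now choose $j_0$, then $J$, then $\delta$.
\end{proof}

\begin{proposition}[Cutting lemma]\label{prop:cut}
For every $\eps>0$ there is $K=K(\eps)$, and for every $q>0$ there is $M=M(\eps,q)$, such that the following holds for every rule of scale $m$ and density at least $q$, every $n\ge Mm$ and every $x$. With probability at least $1-\eps$, there is a dual circuit in $\La(x,7n/4)\setminus\La(x,5n/4)$ that surrounds $\La(x,n)$ and has at most $K$ gates, all of which are marked.
\end{proposition}

\begin{proof}
By (P1), Menger's theorem and duality, there is $K$ such that, with probability at least $1-\eps/2$, some dual circuit in $\La(x,8n/5)\setminus\La(x,7n/5)$ surrounds $x$ and has at most $K$ gates. If it has no gate, we are done. Otherwise its gates divide it into at most $K$ blocking arcs.

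Put $\eta_0:=1/(100K)$. Given $\eta_i$, where $0\le i\le K$, let $\ell_i:=\eta_in/4$, and take $O(\eta_i^{-2})$ boxes $\La(x_*,\ell_i)$ whose central halves cover $\La(x,2n)$. Choose $\delta_i$ so that the conclusion of Lemma \ref{lem:link} holds in all these boxes with probability at least $1-\eps/(2K+2)$. Put $\eta_{i+1}:=\delta_i\eta_i/(8K)$. For large $M$ all these applications are allowed and $\eta_{K+1}n\ge1$. Suppose that all the conclusions hold.

For some $i\le K$, no arc has diameter in $[\eta_{i+1}n,\eta_in)$. Call an arc long if its diameter is at least $\eta_in$. There is at least one long arc. The part of the circuit between two consecutive long arcs has diameter at most $2K\eta_{i+1}n=\delta_i\ell_i$. It therefore lies in one of the boxes $W$ above, and both adjacent long arcs reach $\partial W$. We can replace it by a dual path in $W$ that crosses at most one open edge, which is marked. These replacements do not change the winding number around $x$. The resulting loop contains the required circuit.
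\end{proof}

\section{Resistance estimates}\label{sec4}

This section concerns unit conductances. Put
\[
\mcC(x,\ell):=\min\big\{\mcE(g):\ g=1\hbox{ on }\La(x,\ell),\ g=0\hbox{ on and outside }\partial\La(x,2\ell)\big\}.
\]
Fix an absolute constant $\eps_0\le2^{-8}$. We require it to be less than half the infimum over $\ell$ of $\bP(\mcC(0,\ell)>0)$, and less than half the absolute constant $q_0$ in the proof of Lemma \ref{lem:lens}. Let $a(n)$ be the largest number $a$ such that
\begin{equation}\label{e:a}
\bP\big(\mcC(0,\ell)\le1/a\big)\ge1-\eps_0\quad\hbox{ for all }\ell\ge n.
\end{equation}
The function $a$ is nondecreasing. A linear cutoff gives $\mcC(0,\ell)\le C$, and a single open crossing gives $\mcC(0,\ell)\ge c\ell^{-2}$. Hence
\begin{equation}\label{e:poly}
c\le a(n)\le Cn^2 .
\end{equation}

\subsection{Lower bounds}
An edge $e$ of $\La_m$ is \emph{$b$-weak} if there is a function $g$, vanishing on and outside $\partial\La_m$, such that $|\nabla g(e)|=1$ and the energy of $g$ on the open edges other than $e$ is at most $1/b$. This defines the $b$-weak rule of scale $m$. Let $K_0:=K(\eps_0)$ be the constant of Proposition \ref{prop:cut}.

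\begin{lemma}\label{lem:weak}
If the $b$-weak rule of scale $m$ has density at least $q$, then $a(Mm)\ge b/K_0$, where $M$ depends only on $q$.
\end{lemma}

\begin{proof}
For $\ell\ge Mm$, take the circuit of Proposition \ref{prop:cut} with $n=\ell$ and $\eps=\eps_0$. Start from the indicator function of its inside. For each gate $e$, add or subtract the corresponding function $g$ so as to cancel the jump across $e$. These functions live in disjoint boxes within the annulus. The result shows that $\mcC(0,\ell)\le K_0/b$.
\end{proof}

\begin{lemma}\label{lem:growth}
There is $\beta>0$ such that $a(n')\ge c(n'/n)^\beta a(n)$ for all $n'\ge n\ge1$.
\end{lemma}

\begin{proof}
Let $m=2^Jn$ with $J\ge7$. By Lemma \ref{lem:amp}(a) and (P4), the cross $(0,m)$ has a neck $e$ in $\La_n$ with probability at least $c4^{-J}$. The variables $\mcC(0,2^jn)$, $0\le j<J$, are independent. The probability that more than half of them exceed $1/a(n)$ is at most $2^J\eps_0^{J/2}\le8^{-J}$. Fix $J\ge4K_0$ so large that $8^{-J}\le\frac c24^{-J}$.

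Then, with probability bounded below, $e$ exists and at least $J/2$ of the conductances are at most $1/a(n)$. Averaging the corresponding potentials gives a function $\phi$ that equals $1$ on $\La_n$, vanishes on and outside $\partial\La_m$, and has energy at most $2/(Ja(n))$. The endpoints of a neck lie in different components of the open subgraph of $\La_m$ with the neck removed. Multiplying $\phi$ by the indicator of one of these two components shows that $e$ is $(Ja(n)/2)$-weak. Lemma \ref{lem:weak} gives $a(M'n)\ge2a(n)$ for an absolute constant $M'$. Iterating proves the lemma.
\end{proof}

\subsection{Upper bounds}
The next lemma is proved by turning a large resistance into a weak neck.

\begin{lemma}\label{lem:gates}
For every $\eps>0$ there are $K,M$ such that the following holds for $n\ge M$. With probability at least $1-\eps$, there is a dual circuit in $\La_{2n}$ that surrounds $\La_n$, has at most $K$ gates, and has the following property. If the inner endpoints of two gates are joined by an open path inside the circuit, then the effective resistance between them in the open subgraph of $\La_{3n}$ is at most $Ma(Mn)$.
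\end{lemma}

\begin{proof}
Let $K:=K(\eps/4)$. Suppose that the assertion, with a number $b$ in place of $Ma(Mn)$, has probability less than $1-\eps$. We show that the $b$-weak rule of scale $4n$ then has density bounded below in terms of $\eps$. By Lemma \ref{lem:weak}, this suffices. All constants in the proof may depend on $\eps$.

\smallskip
\noindent\emph{Step 1: local connections.}
Apply Proposition \ref{prop:cut} to the trivial rule of scale $m$, where $m$ is a small multiple of $n$. With probability at least $1-\eps/4$, it gives a circuit $\gamma$ with at most $K$ gates, all marked.

Call a vertex \emph{$r$-passing} if it lies on a simple open path both of whose halves reach distance $r$ from it. Put $r_0:=m$, and let each of $r_1,r_2,r_3$ be a sufficiently small multiple of the previous one. With probability at least $1-\eps/4$, the following holds for $k=1,2,3$:
\begin{itemize}
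\item[(L$_k$)] any two $(r_{k-1}/10)$-passing vertices of $\La_{3n}$ at distance at most $100r_k$ are joined by an open path of diameter at most $r_{k-1}/10$.
\end{itemize}
Indeed, a failure produces two distinct local clusters, each with two disjoint arms, separated by two blocking arms. By (P3) and a union bound, this has probability at most $C(n/r_k)^2(r_k/r_{k-1})^{2+c}$.

Hence, with probability at least $\eps/2$, the circuit $\gamma$ exists, (L$_1$)--(L$_3$) hold, and there are gates $e_1,e_2$ with the following property. Their inner endpoints $x_1,x_2$ are joined by a simple open path $\Gamma$ inside $\gamma$, but the resistance between $x_1$ and $x_2$ in $\La_{3n}$ exceeds $b$. In Steps 2 and 3 we work on this event.

\smallskip
\noindent\emph{Step 2: the ends of $\Gamma$ are accessible.}
Since $e_i$ is a neck and gates are $8m$ apart, there is a simple open path that starts at $x_i$ with $e_i$, continues outside $\gamma$, and reaches distance $m$ from $x_i$ while staying within distance $3m$. Let $\Gamma_i$ be its initial part, up to the first vertex $v_i$ at distance $m/2$ from $x_i$. All vertices of $\Gamma_1\cup\Gamma\cup\Gamma_2$ are $(m/5)$-passing. The vertex $v_i$ is outside $\gamma$ and far from all gates, so (L$_1$) gives $\dist(v_i,\Gamma)>100r_1$.

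Let $N$ be the union of the closed squares of the grid $r_2\Z^2$ within distance $r_2$ of $\Gamma$. Let $O$ be the unbounded component of its complement. We claim that $v_i\in O$. Otherwise $N$ contains a loop winding around $v_i$. Replace this loop by a cyclic sequence of nearby vertices of $\Gamma$, with steps at most $10r_2$, and join consecutive vertices by simple paths given by (L$_2$). These paths stay inside $\gamma$, since leaving and returning would need two distinct gates. We obtain an open loop inside $\gamma$ that winds around $v_i$. This is impossible, because $v_i$ is outside $\gamma$.

Cut $\Gamma_i$ at its first vertex $z_i$ in $\overline O$, and put $\Gamma^+:=\Gamma_1\cup\Gamma\cup\Gamma_2$. Then $\Gamma^+$ avoids $O$, and $z_i\in\partial O$ is at distance at least $r_2$ from $\Gamma$. The set $O$ is the exterior of a connected union of boundedly many grid squares, and $|z_1-z_2|\ge6m$. Hence there are arcs $\tau_1,\tau_2$ from $z_1,z_2$ to the left and right sides of $H(0,4n)$ that follow the horizontal axis outside $\La_{3n}$ and satisfy
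\[
\dist(\tau_1,\tau_2)\ge c_1r_2,\qquad \dist(y,O^c)\ge c_1\big(|y-z_i|\wedge r_2\big)\quad\hbox{ for }y\in\tau_i .
\]
Here $c_1\in(0,1)$ depends only on $n/r_2$. We may assume that $r_3$ was chosen much smaller than $c_1^2r_2$.

\smallskip
\noindent\emph{Step 3: a thin tube.}
We use the grid $r_3\Z^2$. Let $Z_i$ be the box of radius $c_1r_2/10$ centred at the grid point nearest to $z_i$, and let $\lambda Z_i$ denote its concentric dilates. Let $T$ be the union of the grid squares meeting $\Gamma^+$, and let $T^+$ be its $10r_3$-neighbourhood. Let $T_i$ be the union of the grid squares within distance $r_3$ of $\tau_i$. Outside $\frac12Z_1\cup\frac12Z_2$, the sets $T,T_1,T_2$ are at least $100r_3$ apart, and $T_i$ is at least that far from $Z_{3-i}$.

Let $\mcG$ be the graph formed by the open edges of $T^+$ not contained in $Z_1\cup Z_2$. We claim that:
\begin{enumerate}
\item[(i)] an open path in $T$ joins $\frac14Z_1$ to $\frac14Z_2$;
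\item[(ii)] there are an edge $e$ of $T^+$ and a function $g$ such that every path in $\mcG$ from $Z_1$ to $Z_2$ uses $e$, the function $g$ vanishes on $Z_1\cup Z_2$, $|\nabla g(e)|=1$, and $g$ has energy at most $1/b$ on $\mcG\setminus\{e\}$.
\end{enumerate}
The path $\Gamma^+$ gives (i). For (ii), let $P$ be any simple open path in $T^+$ with both endpoints in $\La(x_1,m)\cup\La(x_2,m)$. Each vertex of $P$ is within $12r_3$ of a vertex of $\Gamma^+$. We make two observations.

First, a vertex of $P$ at distance $2m$ from a gate is $(m/2)$-passing, and is far from all gates and from $\Gamma_1\cup\Gamma_2$. It is therefore close to $\Gamma$, and lies inside $\gamma$ by (L$_3$). It follows that $P$ uses no gate other than $e_1,e_2$. Indeed, following $P$ from such a gate to distance $2m$ in both directions would give a path that crosses $\gamma$ once and has both endpoints inside.

Second, suppose that $P$ starts in $Z_i$ and ends at distance at least $r_2$ from $z_i$. Its first vertex at distance $r_2/2$ from $z_i$ is $(r_2/10)$-passing, and is at distance at least $r_2/3$ from $\Gamma$ and from all gates. It is therefore close to $\Gamma_i$, and lies outside $\gamma$ by (L$_3$).

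By these observations, a simple path in $\mcG$ from $Z_1$ to $Z_2$ visits both sides of $\gamma$ before it leaves $\La(x_1,2m)$. It must therefore use $e_1$. They also show that the component $\mcG_0$ of $x_1$ in $\mcG\setminus\{e_1,e_2\}$ misses $Z_1\cup Z_2$ and the outer endpoints of $e_1,e_2$. Take a function that equals $1$ at $x_1$ and $0$ at $x_2$, and has energy at most $1/b$ in $\La_{3n}$. Let $g$ equal this function on $\mcG_0$ and $0$ elsewhere. Then (ii) holds with $e=e_1$.

\smallskip
\noindent\emph{Step 4: a weak neck.}
There are only boundedly many possibilities for $(T,T_1,T_2,Z_1,Z_2)$. We can therefore fix one, with the separation properties above, for which the event $E$ that (i) and (ii) hold has probability at least $c$.

Let $I^+$ be the set of edges in $T_1\cup T_2\cup\frac12Z_1\cup\frac12Z_2$, and let $I^-$ be the set of edges neither in $T$ nor in $I^+$. Condition (i) is increasing and does not involve $I^-$. Condition (ii) is decreasing and does not involve $I^+$. Let $E'$ be the event that:
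\begin{itemize}
\item for $i=1,2$, an open circuit in $\frac12Z_i$ surrounds $\frac14Z_i$, and an open path in $T_i$ joins $\frac14Z_i$ to the corresponding side of $H(0,4n)$;
\item for every grid point $y\in\La_{9n}$ such that all edges of $\La(y,2r_3)$ are in $I^-$, a blocking circuit in $\La(y,2r_3)$ surrounds $\La(y,r_3)$.
\end{itemize}
By (P1) and (P2), $\bP(E\cap E')\ge c$.

On $E\cap E'$ the rectangle $H(0,4n)$ is crossed. Moreover, every open cluster of $\La_{8n}$ with diameter greater than $4r_3$ stays within $3r_3$ of $T\cup I^+$. By the separation properties, every open left-right crossing of $V(0,4n)$ contains a path in $\mcG$ from $Z_1$ to $Z_2$. Thus $e$ is a neck of $(0,4n)$.

Let $\wt g$ equal $g$ at the vertices of $T^+$ that lie in the cluster of $e$ in $\La_{8n}$, and $0$ elsewhere. Every open edge along which $\wt g$ varies belongs to $\mcG$, and $\wt g=g$ at both its endpoints. Hence $e$ is $b$-weak.
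\end{proof}

\subsection{Energy in terms of current}
For a finite set $A$ of edges, let
\[
\Phi_A(f):=\sup_{t}\sum|\nabla f(e)|,
\]
where the sum is over the open edges $e\in A$ such that $t$ lies strictly between the values of $f$ at the endpoints of $e$. This is the largest current across a level. Integrating over $t\in(t_1,t_2)$ gives
\begin{equation}\label{e:coarea}
\mcE_A\big((f\vee t_1)\wedge t_2\big)\le(t_2-t_1)\,\Phi_A(f).
\end{equation}
In particular, $|f(u)-f(v)|$ is at most $\Phi_A(f)$ times the effective resistance between $u$ and $v$ in the open edges of $A$.

Let $\mcQ_k$ be the set of dyadic squares $Q=x_Q+[0,2^k)^2$, where $x_Q\in2^k\Z^2$. An edge belongs to $Q$ if its lower or left endpoint does. Put $Q^*:=\La(x_Q,3\cdot2^k)$ and
\[
X(Q):=\sup\big\{\mcE_Q(f):\ f\hbox{ is harmonic in the interior of }Q^*,\ \Phi_{Q^*}(f)\le1\big\}.
\]
This variable depends only on $\omega$ in $Q^*$, and $X(Q)\le2\cdot4^k$. If $Q$ is partitioned into dyadic squares $Q'$, then $(Q')^*\subset Q^*$, and so
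\begin{equation}\label{e:subadd}
X(Q)\le\sum_{Q'}X(Q').
\end{equation}

\begin{proposition}\label{prop:moments}
For every $s<\infty$ there are $C_s,M_s$ such that
\[
\|X(Q)\|_{L^s(\bP)}\le C_s\,a(M_s2^k)\quad\hbox{ for all }k\ge0\hbox{ and }Q\in\mcQ_k.
\]
\end{proposition}

\begin{proof}
We first show that for every $\eps>0$ there is $M$ such that
\begin{equation}\label{e:tight}
\bP\big(X(Q)>b_k\big)\le\eps,\quad\hbox{ where }b_k:=Ma(M2^k).
\end{equation}
For bounded $k$ this follows from \eqref{e:poly}. Otherwise take the circuit of Lemma \ref{lem:gates} around $x_Q$, with $n=2^k$, and let $b$ be the bound on resistances given there. Let $f$ be as in the definition of $X(Q)$.

On an open cluster of the inside of the circuit, $f$ attains its extreme values at inner endpoints of gates, or is constant. By \eqref{e:coarea}, its oscillation on the cluster is at most $b$, and then its energy on the cluster is at most $b$. At most $K$ clusters are incident to gates. Thus $X(Q)\le Kb$, which proves \eqref{e:tight}.

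We may assume $s\ge2\vee(4/\beta)$. Write $u_k:=\|X(Q)\|_{L^s}$ for $Q\in\mcQ_k$. By \eqref{e:tight}, $\bE X(Q)\le b_k+\eps^{1/2}u_k$. Partition $Q$ into $4^j$ squares of $\mcQ_{k-j}$, and split these into boundedly many classes within which the variables $X$ are independent. By \eqref{e:subadd} and Rosenthal's inequality \cite{Ro},
\[
u_k\le C_s\Big(4^j\big(b_{k-j}+\eps^{1/2}u_{k-j}\big)+4^{j/s}u_{k-j}\Big).
\]
Lemma \ref{lem:growth} gives $b_{k-j}\le C2^{-\beta j}b_k$, with $C$ independent of $M$. Hence
\[
\frac{u_k}{b_k}\le C_s4^j+C_s\big(4^j\eps^{1/2}+2^{-\beta j/2}\big)\frac{u_{k-j}}{b_{k-j}}.
\]
Choose $j$ and then $\eps$ so that the last coefficient is at most $1/2$. Then $\sup_ku_k/b_k<\infty$.
\end{proof}

\section{Exhaustion by lenses}\label{sec5}

\subsection{Lenses}
A \emph{lens} is a finite set $G$ of vertices with the following properties.
\begin{itemize}
\item It is connected by its open edges, that is, by the open edges with both endpoints in $G$.
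\item Exactly two open edges, its \emph{ports}, have exactly one endpoint in $G$. These two endpoints, its \emph{terminals}, are distinct.
\item No single edge of $G$ separates the terminals in $G$.
\end{itemize}
Let $\rho(G)$ be the effective conductance of $G$ between its terminals for the conductances $w$, divided by the same quantity for unit conductances. Using the unit potential and the unit current as competitors, we obtain from \eqref{e:mom} that
\begin{equation}\label{e:rho}
\bE[\rho(G)\mid\omega]\le\Theta\quad\hbox{and}\quad\bE[\rho(G)^{-1}\mid\omega]\le\Theta
\end{equation}
for any lens $G$ chosen as a function of $\omega$.

Let $m\ge128$ be a power of two. The \emph{$m$-core} of a lens is the set of its open edges at distance at least $m/10$ from both ports. An \emph{$m$-lens} is a lens $G$ in the interior of $\La_m$ such that
\begin{equation}\label{e:core}
\mcE_{\text{core}}(f)\ge a(m/8)\,(\nabla f(e))^2
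\end{equation}
for either port $e$ and every $f$ that is harmonic at all vertices of $G$. We use the same name for translates.

\begin{lemma}\label{lem:lens}
There is an absolute constant $q_1>0$ such that, for every such $m$, there is $t_m\in[(2\Theta)^{-1},2\Theta]$ for which both of the following rules of scale $m$ have density at least $q_1$:
\begin{itemize}
\item the admissible edges are the ports of $m$-lenses with $\rho\le t_m$;
\item the admissible edges are the ports of $m$-lenses with $\rho\ge t_m$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s=m/128$ and $y_\pm=(\pm m/2,0)$. We require the following.
\begin{itemize}
\item The crosses $(y_\pm,s)$ have necks $e_\pm$.
\item Their facing ends are attached to two disjoint open paths, one in the upper half and one in the lower half of the horizontal strip between the centres.
\item Their other horizontal ends are attached to open paths in $H(0,m)$ that reach its left and right sides.
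\item Their top ends are attached to a common blocking path in $\La_{3m/4}$, which is also joined to the top of $V(0,m)$. The same holds for the bottom ends.
\end{itemize}
By (P1) and (P2), all this occurs with probability at least an absolute constant $q_0>0$.

On this event, the part of the cluster between $e_-$ and $e_+$ is enclosed by blocking paths, and is attached to the rest only by $e_\pm$. Consider $e_-$, $e_+$ and the edges of this part that separate them. These edges are linearly ordered, and each is a neck of $(0,m)$. Because of the two disjoint paths, each lies in $\La(y_-,2s)$ or in $\La(y_+,2s)$. So there are two consecutive ones, one in each box. The component between them is a lens $G$ in the interior of $\La_m$.

Since $\eps_0\le q_0/2$, with probability at least $q_0/2$ we also have $\mcC(y_-,m/8)\le1/a(m/8)$. Let $g$ be the corresponding potential. It equals $1$ at one terminal and $0$ at the other, and on $G$ its gradient is supported in the core. If $f$ is harmonic on $G$, summation by parts gives $|\nabla f(e)|=|\mcE_G(f,g)|$ for either port $e$. The Cauchy--Schwarz inequality now gives \eqref{e:core}.

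Thus, with probability at least $q_0/2$, some $m$-lens has a port that is a neck of $(0,m)$. On this event select one such lens as a function of $\omega$, and let $t_m$ be a conditional median of its ratio $\rho$. The densities are then at least $q_1:=q_0/4$, and the bounds on $t_m$ follow from \eqref{e:rho}.
\end{proof}

\subsection{Lenses carry almost all the energy}
Given $n=2^N$ and a number $\kappa_N$, let $\mathcal L^-$ be the set of all lenses of diameter at most $n$ with $\rho\le\kappa_N$. Let $\mathcal L^+$ be the set of those with $\rho\ge\kappa_N$. Let $U^\pm$ be the set of open edges that are not edges of any lens in $\mathcal L^\pm$.

\begin{proposition}\label{prop:exh}
For every $A>0$ there are $\alpha,C>0$, depending only on $A$, and deterministic numbers $\kappa_N\in[(2\Theta)^{-1},2\Theta]$, $N\ge1$, with the following property. For each $Q_0\in\mcQ_N$ there is an event $\mathcal B(Q_0)$, determined by the variables in $\La(x_{Q_0},9n)$, such that $\bP(\mathcal B(Q_0))\le Cn^{-A}$ and, outside $\mathcal B(Q_0)$,
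\begin{equation}\label{e:exh}
\mcE_{U^\pm\cap Q_0}(f)\le Cn^{-\alpha}\,\mcE_{\La(x_{Q_0},9n)}(f)
\end{equation}
for every $f$ that is harmonic on $\La(x_{Q_0},9n)$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. All constants may depend on $A$. Put $t:=128(A+3)$ and $\eps:=2^{-t}$. Let $K$ and $M'$ be given by Proposition \ref{prop:cut} for $\eps$ and $q_1$, with $M'\ge2$ a power of two, and put $m_k:=2^k/M'$.

For $Q\in\mcQ_k$, let $\wh Q$ be the union of $Q$ and its eight neighbours in $\mcQ_k$, and let $\wh X(Q)$ be the sum of $X$ over these nine squares. Write $Q_k(z)$ for the square of $\mcQ_k$ that contains $z$.

\smallskip
\noindent\emph{Step 1: $\wh X$ is controlled at most scales.}
We claim that there are $M,\lambda$ such that, with $b_k:=a(M2^k)$ and for each $z$,
\begin{equation}\label{e:ld}
\bP\Big(\#\big\{1\le k\le N:\ \wh X(Q_k(z))>\lambda b_k\big\}>N/128\Big)\le2^{-(A+2)N}.
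\end{equation}
For $j\ge4$, let $Y_j$ be the sum of $X$ over the squares of $\mcQ_{j-4}$ that partition $\wh Q_j(z)\setminus\wh Q_{j-1}(z)$. For $j=1,2,3$, let $Y_j$ be a sufficiently large constant. By \eqref{e:subadd},
\[
\wh X(Q_k(z))\le\sum_{j\le k}Y_j .
\]
The variable $Y_j$ depends only on edges at distance between $2^{j-2}$ and $3\cdot2^j$ from $z$. So the $Y_j$ are independent within each residue class modulo $4$.

Take $s>10t/\beta$, and let $M\ge M_s$ be a power of two. Proposition \ref{prop:moments} gives $\|Y_j\|_{L^s}\le Cb_j$. Let $\zeta_j$ be the number of integers $i\ge0$ with $Y_j>\lambda'2^{\beta i/2}b_j$. Then
\[
\bP(\zeta_j>i)\le(C/\lambda')^s\,2^{-\beta si/2},
\]
so $\bE\,2^{4t\zeta_j}\le2$ for large $\lambda'$. H\"older's inequality over the four classes gives $\bE\,2^{t(\zeta_1+\dots+\zeta_N)}\le2^N$.

If $Y_j\le\lambda'2^{\beta(k-j)/2}b_j$ for all $j\le k$, then $\wh X(Q_k(z))\le C\lambda'b_k$ by Lemma \ref{lem:growth}. This condition fails for at most $\zeta_1+\dots+\zeta_N$ values of $k\le N$. Markov's inequality now proves \eqref{e:ld}.

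\smallskip
\noindent\emph{Step 2: choice of scales and of $\kappa_N$.}
By telescoping and \eqref{e:poly},
\[
\sum_{N/2\le k\le N}\log\frac{b_k}{a(m_k/8)}\le CN,
\]
and each term is nonnegative. Hence there is $C_1$ such that the set
\[
\mcJ:=\big\{k\in4\Z\cap[N/2,N]:\ b_k\le C_1a(m_k/8)\big\}
\]
has at least $N/16$ elements. Let $\kappa_N$ be a median of the numbers $t_{m_k}$, $k\in\mcJ$. We prove \eqref{e:exh} for $U:=U^-$. The proof for $U^+$ is the same with the inequalities on $\rho$ reversed, and $\mathcal B(Q_0)$ is the union of the two exceptional events.

Let $\mcJ':=\{k\in\mcJ:t_{m_k}\le\kappa_N\}$, so that $\#\mcJ'\ge N/32$. Call a square $Q\subset Q_0$ of $\mcQ_k$, with $k\in\mcJ'$, \emph{good} if both of the following hold:
\begin{itemize}
\item $\wh X(Q)\le\lambda b_k$;
\item the circuit of Proposition \ref{prop:cut}, with $4\cdot2^k$ in place of $n$, exists around $x_Q$ for the rule of $m_k$-lenses with $\rho\le t_{m_k}$.
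\end{itemize}
For the squares $Q_k(z)$, $k\in\mcJ'$, the second condition depends on disjoint annuli. It therefore fails more than $N/128$ times with probability at most $2^N\eps^{N/128}=2^{-(A+2)N}$. Combine this with \eqref{e:ld} and take a union bound over $z$. Outside an event of probability $Cn^{-A}$, every $z\in Q_0$ lies in at least $N/64$ good squares. The rest of the proof is deterministic.

\smallskip
\noindent\emph{Step 3: one good square.}
Let $Q\in\mcQ_k$ be good, and let $\gamma$ be its circuit. Let $W(Q)$ be the set of open edges of $\wh Q$ that are joined to an edge of $U\cap Q$ by an open path in $\wh Q$. Let $\mcK$ be the union of those open clusters of the inside of $\gamma$ that contain an edge of $U\cap Q$. Each gate incident to $\mcK$ is a port of an $m_k$-lens in $\mathcal L^-$, and these lenses lie in disjoint boxes. Let $S(Q)$ be the union of their cores.

The function $f\1_{\mcK}$ is harmonic in the interior of $\La(x_Q,4\cdot2^k)$. By conservation of current, its current across any level in this box is at most
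\[
I:=\sum|\nabla f(e)|,
\]
where the sum is over the gates incident to $\mcK$. The definition of $X$, the Cauchy--Schwarz inequality and \eqref{e:core} give
\begin{equation}\label{e:cacc}
\mcE_{W(Q)}(f)\le\wh X(Q)\,I^2\le\frac{\lambda b_kK}{a(m_k/8)}\,\mcE_{S(Q)}(f)\le C\,\mcE_{S(Q)}(f).
\end{equation}

\smallskip
\noindent\emph{Step 4: hole filling.}
For an open edge $e$, let $d(e)$ be the least diameter of an open path that contains $e$ and an edge of $U$. If $e\in S(Q)$ with $Q\in\mcQ_k$, then $e$ is joined to $U\cap Q$ within $\La(x_Q,8\cdot2^k)$. On the other hand, $U$ contains no edge of the lens of $e$, so any open path from $e$ to $U$ contains a port of that lens. Thus
\[
m_k/10\le d(e)\le16\cdot2^k .
\]
It follows that each edge lies in $S(Q)$ for only boundedly many good squares $Q$.

The \emph{rank} of a good square is the number of good squares containing it. Let $W_i$ be the union of the sets $W(Q)$ over the good squares of rank $i$, and put $h_i:=\mcE_{W_i}(f)$. If $Q$ has rank greater than $i$, it lies in a good square $Q'$ of rank $i$ whose side is at least $16$ times larger. Hence $S(Q)\subset W(Q')$. Summing \eqref{e:cacc} and using the bounded overlap, we get
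\[
\sum_{j>i}h_j\le Ch_i\quad\hbox{ for }i\ge1,\qquad\sum_{j\ge1}h_j\le C\,\mcE_{\La(x_{Q_0},9n)}(f).
\]
The first inequality shows that $\sum_{j\ge i}h_j$ decreases by a factor of at most $C/(C+1)$ when $i$ increases by one. Since $U\cap Q_0\subset W_i$ for $i\le N/64$, we obtain \eqref{e:exh}.
\end{proof}

\subsection{Comparison of energies}
Consider a finite network of open edges with a set of boundary vertices. Let $f$ be harmonic off the boundary, and put $\nu:=\mcE(f)$. Let $\nu^w$ be the least value of $\mcE^w$ among functions with the same boundary values as $f$.

Call a lens \emph{active} if it contains no boundary vertex and $f$ is not constant on it. The current through the ports of an active lens is nonzero. Let $U_f^\pm$ be the set of open edges that are not edges of any active lens in $\mathcal L^\pm$. For a square $Q_0$ such that $\La(x_{Q_0},9n)$ lies in the network away from the boundary, $f$ has the same energy on $U_f^\pm\cap Q_0$ as on $U^\pm\cap Q_0$.

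\begin{lemma}\label{lem:comp}
We have
\[
\nu^w\le\kappa_N\nu+\mcE^w_{U^-_f}(f)\quad\hbox{and}\quad
\nu^2\le\nu^w\Big(\kappa_N^{-1}\nu+\mcE^{1/w}_{U^+_f}(f)\Big).
\]
\end{lemma}

\begin{proof}
We first show that two active lenses $G,G'$ that intersect are nested. Suppose not. Since both are connected, each has a port of the other among its edges.

If exactly one port of $G'$ is an edge of $G$, it is the only open edge between $G\cap G'$ and $G\setminus G'$. It carries current, so it separates the terminals of $G$, contrary to the definition of a lens. Hence both ports of $G'$ are edges of $G$, and conversely. Then $G\cup G'$ is an entire cluster on which $f$ is harmonic. So $f$ is constant there, which is a contradiction.

The maximal active lenses of $\mathcal L^-$ are therefore disjoint. In each such lens $G$, replace $f$ by the function of least $w$-energy with the same values at the terminals. The new function has $w$-energy $\rho(G)\mcE_G(f)\le\kappa_N\mcE_G(f)$ on $G$, and the same gradient as $f$ on $U_f^-$. This proves the first inequality.

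Similarly, in each maximal active lens of $\mathcal L^+$, replace the flow $\nabla f$ by the $w$-current of the same strength. The new flow $\theta$ has the same divergence as $\nabla f$, and
\[
\sum_e\theta(e)^2/w_e\le\kappa_N^{-1}\nu+\mcE^{1/w}_{U_f^+}(f).
\]
If $h$ attains $\nu^w$, then $\sum_e\theta(e)\nabla h(e)=\nu$. The Cauchy--Schwarz inequality gives the second inequality.
\end{proof}

\section{Convergence}\label{sec6}

We fix a large absolute constant $A$ in Proposition \ref{prop:exh}. The two lower bounds that it must satisfy appear below.

\subsection{Strong homogenization}
We need one known estimate away from criticality. It follows from the polynomial upper bound on the correlation length and exponential decay beyond that length \cite{Ke,No}. Let $O(x,\ell)$ be the event that an open circuit in $\La(x,2\ell)\setminus\La(x,\ell)$ surrounds $\La(x,\ell)$. There is an absolute constant $C_0\ge1$ such that
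\begin{equation}\label{e:corr}
\bP_p\big(O(x,\ell)^c\big)\le C\exp\big(-c\,\ell\,(p-1/2)^{C_0}\big)\quad\hbox{ for }p>1/2.
\end{equation}

Fix $\xi$. Let $f=f_L$ minimize $\mcE_{\La_L}$ with boundary values $\xi\cdot x$, and let $\nu=\nu_L$ be its energy. We choose $f$ as a function of $\omega$ alone. The following lemma prevents the energy from concentrating on rare squares.

\begin{lemma}\label{lem:resample}
Let $\La(x,2\ell)$ lie in the interior of $\La_L$. Let $\omega,\omega'\in O(x,\ell)$ agree outside $\La(x,\ell)$, and let $f,f'$ be their minimizers. Then
\[
\mcE_{\La(x,\ell)}(f)\le C\ell^4\,\mcE'_{\La(x,2\ell)}(f'),
\]
where $\mcE'$ is the energy in $\omega'$.
\end{lemma}

\begin{proof}
Let $\nu,\nu'$ be the two minimal energies, and put $D:=\mcE'_{\La(x,2\ell)}(f')$. Let $\gamma$ be an open circuit as in $O(x,\ell)$. The sum of $|\nabla f'|$ over the $\omega'$-open edges on or inside $\gamma$ is at most $C\ell\sqrt D$.

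Let $\wt f$ equal $f'$ on and outside $\gamma$. Strictly inside $\gamma$, let it be a constant equal to one of the values of $f'$ on $\gamma$. In $\omega$, its energy on and inside $\gamma$ is at most $C\ell^4D$. Hence $\mcE(\wt f)\le\nu'+C\ell^4D$.

Next, reroute along $\gamma$ the part of the flow $\nabla f'$ that lies inside $\gamma$. This gives a flow $\theta$ on the open edges of $\omega$, with the same divergence as $\nabla f'$, such that $\sum\theta^2\le\nu'+C\ell^4D$. Therefore
\[
\nu\ge2\sum\theta\,\nabla f-\sum\theta^2=2\nu'-\sum\theta^2\ge\nu'-C\ell^4D .
\]
By orthogonality, $\mcE(f-\wt f)=\mcE(\wt f)-\nu\le C\ell^4D$. The lemma follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $n=2^N$, and suppose that
\begin{equation}\label{e:range}
n^{-4}\le p-1/2\le n^{-2}.
\end{equation}
On a box of radius $9n$, the density of $\bP_p$ with respect to $\bP_{1/2}$ is at most $(2p)^{Cn^2}\le C$. Hence $\bP_p(\mathcal B(Q))\le Cn^{-A}$ for $Q\in\mcQ_N$. We claim that
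\begin{equation}\label{e:left}
\limsup_{L\to\infty}\frac{\bE_p\,\mcE_{U_f^\pm}(f)}{\bE_p\,\nu}\le Cn^{-\alpha}.
\end{equation}
Here we may assume $\alpha\le1$. Recall that $L^{-2}\bE_p\nu\to4\sigma(p)>0$.

First consider the boundary layer $\La_L\setminus\La_{L'}$, where $L'=L-3\sqrt L$. Extend $f_{L'}$ to $\La_L$ by the affine function, and call the result $\wt f$. Its energy in the layer is $o(L^2)$, and
\[
\bE_p\,\mcE(\wt f-f)=\bE_p\,\mcE(\wt f)-\bE_p\,\nu=o(L^2).
\]
So the expected energy of $f$ in the layer is $o(L^2)$.

Now consider the squares $Q\in\mcQ_N$ that meet $\La_{L'}$. By \eqref{e:exh}, those for which $\mathcal B(Q)$ does not occur contribute at most $Cn^{-\alpha}\nu$ to $\mcE_{U_f^\pm}(f)$.

For the others, put $\ell_j:=10n2^j$, and let $j_Q$ be the first $j\ge0$ for which $O(x_Q,\ell_j)$ occurs. The event $\mathcal B(Q)\cap\{j_Q\ge j\}$ is determined by the variables in $\La(x_Q,\ell_j)$. By independence, \eqref{e:corr} and \eqref{e:range}, its probability is at most
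\[
p_j:=Cn^{-A}\exp\big(-c\,\ell_j\,n^{-4C_0}\big).
\]
For $\ell_j\le\sqrt L$, resample the variables in $\La(x_Q,\ell_j)$ and apply Lemma \ref{lem:resample}. The new minimizer has the same law as $f$, and is independent of the original variables in this box. Hence
\[
\bE_p\big[\mcE_Q(f);\ \mathcal B(Q),\ j_Q=j\big]\le C\ell_j^4\,p_j\;\bE_p\,\mcE_{\La(x_Q,2\ell_j)}(f).
\]
Each edge lies in at most $C\ell_j^2$ of the boxes on the right. Summing over $Q$ and $j$ therefore gives at most
\[
C\sum_j\ell_j^6\,p_j\;\bE_p\nu\le Cn^{24C_0-A}\,\bE_p\nu .
\]
We take $A\ge24C_0+1$. The remaining case $\ell_{j_Q}>\sqrt L$ contributes $o(1)$, by \eqref{e:corr} and the bound $\nu\le CL^2$. This proves \eqref{e:left}.

Since $f$ is independent of $w$, the Cauchy--Schwarz inequality and \eqref{e:mom} give
\begin{equation}\label{e:cs}
\bE_p\,\mcE^{w^{\pm1}}_{U}(f)\le\Theta\,(\bE_p\nu)^{1/2}\,\big(\bE_p\,\mcE_U(f)\big)^{1/2}
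\end{equation}
for any random set $U$ of edges, even one that depends on $w$. Take expectations in the first inequality of Lemma \ref{lem:comp}. In the second, take square roots and then expectations, and apply the Cauchy--Schwarz inequality. Letting $L\to\infty$, we obtain
\[
\frac{\sigma^w(p,\xi)}{\sigma(p)}\le\kappa_N+C\Theta n^{-\alpha/2},\qquad
\frac{\sigma(p)}{\sigma^w(p,\xi)}\le\kappa_N^{-1}+C\Theta n^{-\alpha/2}.
\]
Since $\kappa_N^{\pm1}\le2\Theta$, it follows that
\begin{equation}\label{e:final}
\left|\log\frac{\sigma^w(p,\xi)}{\kappa_N\,\sigma(p)}\right|\le C\Theta^22^{-\alpha N/2}
\end{equation}
for every $p$ satisfying \eqref{e:range} and every $\xi$.

The ranges \eqref{e:range} for $N$ and $N'$ overlap when $N\le N'\le2N$. So \eqref{e:final} gives $|\log(\kappa_N/\kappa_{N'})|\le C\Theta^22^{-\alpha N/2}$ for such $N'$. Hence $\kappa_N$ converges to a limit $\kappa$, and
\begin{equation}\label{e:kappa}
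|\log(\kappa_N/\kappa)|\le C\Theta^22^{-\alpha N/2}.
\end{equation}
The ranges cover $1/2<p\le3/4$. For such $p$, the theorem follows from \eqref{e:final} and \eqref{e:kappa}, with $\alpha/8$ in place of $\alpha$.

Finally, using $f$ and $\nabla f$ unchanged as competitors gives $\Theta^{-1}\le\sigma^w(p,\xi)/\sigma(p)\le\Theta$ for all $p>1/2$. This shows that $\kappa\in[\Theta^{-1},\Theta]$, and covers the case $p>3/4$.
\end{proof}

\subsection{Critical clusters}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $r:=|x-y|$ and $\bP^*:=\bP_{1/2}(\,\cdot\mid x\leftrightarrow y)$. The probability of an arm from a vertex to distance $r$ is at least $c/r$. By (P1) and (P2), it follows that $\bP_{1/2}(x\leftrightarrow y)\ge cr^{-2}$.

Let $f$ be the potential of the unit current from $x$ to $y$, for unit conductances, on their almost surely finite cluster. We take $\{x,y\}$ as the boundary. With $R=R(x,y)$ and $R^w=R^w(x,y)$, we have
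\[
|\nabla f|\le1,\qquad\nu=R,\qquad\nu^w=R^2/R^w .
\]
Choose $N\ge1$ so that $n=2^N\asymp r^{\beta/8}$. Each of the following statements holds with $\bP^*$-probability at least $1-C/r$.
\begin{enumerate}
\item The cluster lies in $\La(x,r^B)$. This follows from (P1) if $B$ is a large absolute constant.
\item No event $\mathcal B(Q)$ occurs for a square $Q\in\mcQ_N$ meeting $\La(x,r^B)$. This holds if $A\ge8(2B+3)/\beta$.
\item $R\ge cr^{\beta/2}$. Indeed, there are $\frac12\log_2r-O(1)$ disjoint dyadic annuli around $x$, of radii at least $\sqrt r$, that separate $x$ from $y$. Under $\bP_{1/2}$, all of them have conductance greater than $1/a(\sqrt r)$ with probability at most $Cr^{-4}$. Otherwise $R\ge a(\sqrt r)$, and Lemma \ref{lem:growth} applies.
\end{enumerate}
When all three hold, the energy of $f$ within distance $20n$ of $x$ or $y$ is at most $Cn^2\le Cr^{-\beta/4}R$. All other squares satisfy \eqref{e:exh}. Since $\mcE_{U_f^\pm}(f)\le R$ in any case, we obtain
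\[
\bE^*\big[\mcE_{U_f^\pm}(f)/R\big]\le Cr^{-2\alpha'}
\]
for an absolute constant $\alpha'>0$.

Put $\delta^-:=\mcE^w_{U_f^-}(f)/R$ and $\delta^+:=\mcE^{1/w}_{U_f^+}(f)/R$. As in \eqref{e:cs}, $\bE^*\delta^\pm\le C\Theta r^{-\alpha'}$. Lemma \ref{lem:comp} gives
\[
R/R^w\le\kappa_N+\delta^-\quad\hbox{and}\quad R^w/R\le\kappa_N^{-1}+\delta^+ .
\]
Therefore $|\log(\kappa_NR^w/R)|\le2\Theta(\delta^-+\delta^+)$. Taking expectations and using \eqref{e:kappa} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} M. Aizenman and G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. 63 (1991), 817--835.

\bibitem{AMY} V. Ambrosio, J. Miller and Y. Yuan, \emph{Tightness of approximations to metrics on non-simple conformal loop ensemble gaskets}, preprint, 2025.

\bibitem{BB} M.T. Barlow and R.F. Bass, \emph{The construction of Brownian motion on the Sierpinski carpet}, Ann. Inst. Henri Poincar\'e 25 (1989), 225--257.

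\bibitem{BBKT} M.T. Barlow, R.F. Bass, T. Kumagai and A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpi\'nski carpets}, J. Eur. Math. Soc. 12 (2010), 655--701.

\bibitem{BHHW} M.T. Barlow, K. Hattori, T. Hattori and H. Watanabe, \emph{Weak homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets}, Comm. Math. Phys. 188 (1997), 1--27.

\bibitem{CCQ} S. Cao, Z.-Q. Chen and H. Qiu, \emph{Homogenization of anisotropic diffusion on pre-Sierpi\'nski carpets}, arXiv:2609.04936.

\bibitem{DMMY} I. \DJ ankovi\'c, M. Markering, J. Miller and Y. Yuan, \emph{The scaling limit of random walk and the intrinsic metric on planar critical percolation}, arXiv:2604.14122.

\bibitem{DM} H. Duminil-Copin and I. Manolescu, \emph{Planar random-cluster model: scaling relations}, Forum Math. Pi 10 (2022), e23.

\bibitem{DMT} H. Duminil-Copin, I. Manolescu and V. Tassion, \emph{Planar random-cluster model: fractal properties of the critical phase}, Probab. Theory Related Fields 181 (2021), 401--449.

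\bibitem{GPS} C. Garban, G. Pete and O. Schramm, \emph{Pivotal, cluster, and interface measures for critical planar percolation}, J. Amer. Math. Soc. 26 (2013), 939--1024.

\bibitem{Gr} G. Grimmett, \emph{Percolation}, second edition, Springer, Berlin, 1999.

\bibitem{GK} G. Grimmett and H. Kesten, \emph{First-passage percolation, network flows and electrical resistances}, Z. Wahrsch. Verw. Gebiete 66 (1984), 335--366.

\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li, \emph{Diffusivity and metric exponents for slightly supercritical percolation in high dimensions}, arXiv:2611.30115.

\bibitem{GM} E. Gwynne and J. Miller, \emph{Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$}, Invent. Math. 223 (2021), 213--333.

\bibitem{JKO} V.V. Jikov, S.M. Kozlov and O.A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, Berlin, 1994.

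\bibitem{Ke} H. Kesten, \emph{Scaling relations for 2D-percolation}, Comm. Math. Phys. 109 (1987), 109--156.

\bibitem{KSZ} H. Kesten, V. Sidoravicius and Y. Zhang, \emph{Almost all words are seen in critical site percolation on the triangular lattice}, Electron. J. Probab. 3 (1998), no. 10.

\bibitem{LFT} C.J. Lobb, D.J. Frank and M. Tinkham, \emph{Percolative conduction in anisotropic media: a renormalization-group approach}, Phys. Rev. B 23 (1981), 2262--2268.

\bibitem{MY} J. Miller and Y. Yuan, \emph{Existence and uniqueness of the canonical Brownian motion in non-simple conformal loop ensemble gaskets}, preprint, 2025.

\bibitem{No} P. Nolin, \emph{Near-critical percolation in two dimensions}, Electron. J. Probab. 13 (2008), 1562--1623.

\bibitem{OA} OpenAI, \emph{Conformal limits of critical square-lattice random-cluster interfaces}, preprint, 2026, github.com/openai/math.

\bibitem{Ro} H.P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. 8 (1970), 273--303.

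\bibitem{SS} O. Schramm and J.E. Steif, \emph{Quantitative noise sensitivity and exceptional times for percolation}, Ann. of Math. 171 (2010), 619--672.

\bibitem{Sh} B.I. Shklovskii, \emph{Anisotropy of percolation conduction}, Phys. Status Solidi B 85 (1978), K111--K114.

\bibitem{SL} L.N. Smith and C.J. Lobb, \emph{Percolation in two-dimensional conductor-insulator networks with controllable anisotropy}, Phys. Rev. B 20 (1979), 3653--3658.

\bibitem{VK} J. Vannimenus and M. Kne\v zevi\'c, \emph{Anisotropy of conductivity in exact fractals and percolation systems}, J. Phys. C 17 (1984), 4927--4933.

\bibitem{Wi} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971), 299--308.

\end{thebibliography}

\end{document}
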